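\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\Acal{{\mathcal A}}
\def\Dcal{{\mathcal D}}
\def\Ecal{{\mathcal E}}
\def\Mcal{{\mathcal M}}
\def\Scal{{\mathcal S}}
\def\Zcal{{\mathcal Z}}
\def\eps{\varepsilon}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\Orth{\operatorname{O}}
\newcommand\Res{\operatorname{Res}}
\newcommand\tr{\operatorname{tr}}
\newcommand\vol{\operatorname{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
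\newtheorem{remark}[theorem]{Remark}

\title[Periods of cubic fivefolds]{Theta functions and the periods of cubic fivefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C34, 14J70, 14K25}
\keywords{Cubic hypersurface, period map, theta function}

\begin{document}

\begin{abstract}
The period maps for smooth cubic hypersurfaces of dimension at most four are known to be embeddings. We prove that this is also so in dimension five. Every Hodge isometry between the middle cohomology lattices of two smooth cubic fivefolds is up to sign induced by a unique isomorphism, and the intermediate Jacobian embeds their moduli space in that of principally polarized abelian varieties of dimension $21$. No genericity assumption, level structure or theta characteristic is involved. The cubic is read off from bilinear differential equations of order four for the theta function, which we derive from a Lagrangian fibration.
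\end{abstract}

\maketitle

\section{Introduction}
A Torelli theorem for a family of projective manifolds comes in two strengths. The generic version says that a general member is determined by its polarized Hodge structure. For hypersurfaces this is known in most degrees and dimensions, by the method of Carlson-Griffiths \cite{cg} and Donagi \cite{donagi}. The global version makes that claim for every member and is known for only a few families. For cubics the picture is the one drawn by Looijenga in \cite{fermat}. The period map for cubic fourfolds is an embedding by Voisin's theorem \cite{voisin}, and its image was found by Laza \cite{laza} and Looijenga \cite{l4f}. By adding cubes of new variables to an equation one obtains from this the corresponding results for threefolds and surfaces \cite{act1}, \cite{act2}, \cite{ls}. This has since been extended to fourfolds with other symmetries \cite{yz}, to the orbifold structures \cite{zheng} and in part to mixed characteristic \cite{achter}. All of it stays in dimension $\le 4$. For cubic fivefolds, the best result that we know of in the literature is Donagi's generic one.

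Our aim is to raise the top of this tower by one dimension. We show that \emph{every Hodge isometry between two smooth cubic fivefolds is up to sign induced by a unique isomorphism, and the period map is a locally closed embedding of their moduli space in $\Acal_{21}$.} In particular, a smooth cubic fivefold is determined by its principally polarized intermediate Jacobian. As the moduli space has dimension $35$ and $\Acal_{21}$ has dimension $231$, the methods used for fourfolds are not available.

The model for a first attempt is the cubic threefold, which is the tangent cone of its theta divisor at the only singular point \cite{beauville:theta}. For a fivefold we find a point of multiplicity seven, whose tangent cone is a symmetric determinant. But this point is singled out by a quadratic form on $H_5(Y;\FF_2)$ which is not part of the Hodge structure, and we have no list of the other singular points. So the tangent cone alone does not give a Torelli theorem for the abelian variety. We therefore show that the theta function satisfies certain differential equations of Korteweg-de Vries type. These are invariant under translation, so they belong to the polarized abelian variety itself. The tangent cone serves to recognize them among all such equations, and their coefficients then return the cubic form. The idea of recovering a variety from the equations of its theta function is due, for curves, to Dubrovin \cite{dubrovin}.
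\\

Here is the plan. Section 2 contains the algebra that we need about the Jacobian ring. In Section 3 we determine the leading term of the theta function, by a count of degrees in the manner of Klein's formula for plane quartics and a degeneration to the Segre cubic (for threefolds that degeneration was studied by Gwena \cite{gwena}).

Section 4 is the heart of the matter. The intermediate Jacobians of the fivefolds with a given hyperplane section form an integrable system, found by Iliev-Manivel \cite{im} and compactified by Liu-Liu-Xu \cite{llx}. We compute the Beauville-Bogomolov square of its theta divisor (for cubic threefolds compare Sacc\`a \cite{sacca}) and turn the outcome into differential equations. The Torelli theorem is deduced in \S 5, where we also descend to lower dimensions and say what remains open.

\section{The Jacobian ring of a cubic fivefold}

Let $V$ be the space of linear forms in seven complex variables and put $S_k:=\Sym^kV$. For $F\in S_3$ we denote by $J=J(F)$ the ideal generated by the derivatives $\partial_yF$, $y\in V^*$, and put
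\[
R:=S/J,\qquad T=T(F):=R_2^*\subset S_2^*.
\]
Unless $F$ defines a cone, $\dim T=21$. An element of $S_2^*$ is a quadratic form on $V$, so it has a rank, a kernel and (once we fix a volume element) a determinant. We write $f$ for the restriction of the determinant to $T$.

We think of an element of $\Sym^kT$ as a differential operator on $T$, as a polynomial function on $S_2$, or as a linear form on $\Sym^kS_2$. The functions $Q\mapsto\phi(Q^k)$ with $\phi\in S_{2k}^*$ make up a copy of $S_{2k}^*$ in $\Sym^k(S_2^*)$, which meets $\Sym^kT$ in $R_{2k}^*$. Recall the decompositions into irreducible $\GL(V)$-modules
\[
\Sym^2S_2=S_4\oplus S_{2,2},\qquad \Sym^3S_2=S_6\oplus S_{4,2}\oplus S_{2,2,2}.
\]
For a subspace $K\subset V$, let $\det_K$ be the polynomial $z\mapsto\det(z|K)$ on $S_2^*$ (defined up to a scalar). Then $S_{2,2}$ is spanned by the $\det_K$ with $\dim K=2$, $S_{4,2}$ by the $x^2\det_K$ with $x\in K$ and $\dim K=2$, and $S_{2,2,2}$ by the $\det_K$ with $\dim K=3$. The annihilator of $S_{2,2}$ is $S_4^*$ and that of $S_{4,2}\oplus S_{2,2,2}$ is $S_6^*$.

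In the rest of this section $F$ is \emph{smooth}, that is, defines a smooth fivefold $Y\subset\PP^6$. Then $R$ is a complete intersection, $\dim R_k=\binom 7k$, and multiplication $R_k\times R_{7-k}\to R_7$ is a perfect pairing.

\subsection*{Residues and periods}
We have $H^5(Y;\CC)=H^{3,2}\oplus H^{2,3}$. By Griffiths \cite{griffiths}, the map $Q\mapsto\omega_Q:=\Res_Y(Q\,\Omega/F^3)$ identifies $R_2$ with $H^{3,2}$; here $\Omega$ is the contraction of the volume element with the Euler field. So integration embeds $H_5(Y)$ as a lattice in $T$, and $T/H_5(Y)$ is the principally polarized intermediate Jacobian of $Y$. A symplectic basis $(\alpha_i,\beta_i)_{i=1}^{21}$ of $H_5(Y)$ gives coordinates $u\mapsto\sum u_i\alpha_i$ on $T$ and a period matrix $\tau$, with $\beta_j=\sum_i\tau_{ij}\alpha_i$.

If we move $F$ in the direction $G\in S_3$, then the derivative of $\omega_Q$ is $-3\Res_Y(GQ\,\Omega/F^4)$. The formula of Carlson-Griffiths \cite{cg} for the cup product of this class with $\omega_{Q'}$ amounts to
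\begin{equation}\label{eq:ivhs}
\frac{1}{4\pi\sqrt{-1}}\sum_{i,j}(\partial_G\tau_{ij})\,\alpha_i(Q)\alpha_j(Q')=r(GQQ'),
\end{equation}
where $r=r_F$ is a nonzero linear form on $R_7$. It is independent of the symplectic basis and depends holomorphically on $F$. So the differential of the period map takes $R_3$, the tangent space of the universal deformation of $Y$, isomorphically onto $R_4^*\subset\Sym^2T$.

To a linear form $\ell\in V$ we attach three objects:
\begin{align*}
\rho_\ell&\in R_6^*\subset\Sym^3T, &&\rho_\ell(Q):=r(\ell Q^3),\\
W_\ell&\subset T, &&W_\ell:=\{w\in T: w(\ell V)=0\},\\
z_\ell&\in S_2^*, &&z_\ell(\partial_yF)=\ell(y)\text{ for all }y\in V^*.
\end{align*}
The last one is unique modulo $T$. The map $\ell\mapsto\rho_\ell$ is an isomorphism $V\cong R_6^*$. We have $\dim W_\ell=14$ unless $\ell$ divides a nonzero member of $J_2$. A general $\ell$ does not, because by Bertini the reducible members of $\PP(J_2)$ form a set of dimension $\le 5$.

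\subsection*{The determinant on $T$}
\begin{lemma}\label{lemma:det}
\begin{enumerate}
\item[(i)] For $1\le s\le 6$, no nonzero linear combination of the minors of size $s+1$ vanishes on $T$. The elements of $T$ of rank $\le s$ form a cone of dimension $7s-\binom s2-7$.
\item[(ii)] A general $3$-dimensional subspace $K\subset V$ is the kernel of an element of $T$, and restriction $T\to\Sym^2K^*$ is onto.
\item[(iii)] If $w,z\in S_2^*$, $w$ has rank $\ge3$ and $wz\in S_4^*$, then $z=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The variety $\Dcal_s\subset S_2^*$ of forms of rank $\le s$ has dimension $7s-\binom s2$ and is the quotient of $(V^*)^s$ by $\Orth(s)$ via $(y_i)\mapsto\sum y_i^2$. The seven linear equations of $T$ pull back to the functions $\sum_i\partial_jF(y_i)$. Together with the coordinates of $y_2,\dots,y_s$ these have no common zero but the origin, so they form a regular sequence. They are then also a regular sequence on the direct summand $\CC[\Dcal_s]$. This gives the dimension. It also shows that the intersection of the ideals of $\Dcal_s$ and $T$ is their product, which is zero in degree $s+1$.

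(ii) The subspaces $K$ depend on $12$ parameters. For each of them, the $z\in T$ whose kernel contains $K$ form a space of dimension $\ge 10-7=3$. By (i) there are no elements of rank one, and the pairs $(K,z)$ with $z$ of rank $3$, $2$, $0$ depend on at most $11+3$, $6+6$, $12$ parameters. As these numbers are less than $15$, the first assertion follows.

The second says that $J_2\cap\Sym^2K=0$. The $[x]\in\PP(V)$ with $x^2\in J_2$ form a variety of dimension $e\le2$, since their squares span a space of dimension $\ge\binom{e+2}2$. So the pairs $(K,[Q])$ with $Q\in J_2\cap\Sym^2K$ of rank $3$, $2$, $1$ depend on at most $6$, $6+4$, $2+8$ parameters, and these numbers are less than $12$.

(iii) The hypothesis means that $wz$ annihilates $S_{2,2}$, or
\[
w(x,x)z(x',x')+w(x',x')z(x,x)=2w(x,x')z(x,x')\quad\text{for all }x,x'\in V.
\]
If $w(x,x)=0$, then we can choose $x'$ with $w(x,x')=0\ne w(x',x')$, so that $z(x,x)=0$. Hence $z=cw$. The identity now says that $c$ times every $2\times2$ minor of $w$ vanishes, and so $c=0$.
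\end{proof}

\subsection*{Bilinear equations}
For $P\in\Sym^\bullet T$ and a holomorphic function $\phi$ on $T$, \emph{Hirota's bilinear derivative} is
\[
P[\phi](u):=P(\partial_v)\big(\phi(u+v)\phi(u-v)\big)\big|_{v=0}.
\]
The equation $P[\phi]=0$ is preserved if we translate $\phi$ or multiply it by the exponential of an affine-linear function. We shall often use the following observation: \emph{if $P[\phi]=0$, then the highest degree part of $P$ annihilates, in the same sense, the lowest order term of the Taylor expansion of $\phi$ at any point.}

\begin{proposition}\label{prop:symbols}
\begin{enumerate}
\item[(i)] If $\xi\in\Sym^2T$ and $\xi[f]=0$, then $\xi=0$.
\item[(ii)] Let $\rho\in\Sym^3T$ and let $W\subset T$ be a subspace of dimension $\ge8$ such that $(\rho w)[f]=0$ for all $w\in W$. Then $\rho\in R_6^*$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $K$ be as in Lemma \ref{lemma:det}(ii). At an element of $T$ with kernel $K$, the lowest order term of $f$ is a nonzero multiple of $\det_K$. So the equations in question hold for the determinant on all of $\Sym^2K^*$. For symmetric $3\times3$ matrices we have, with $\#$ denoting the adjugate,
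\[
\det(a+v)\det(a-v)=(\det a)^2-\tr\big((a^\#v)^2\big)+\tr\big((av^\#)^2\big)-(\det v)^2.
\]
The quadratic forms $x\mapsto\tr((bx)^2)$, with $b$ symmetric, span all quadratic forms on the space of symmetric matrices. Indeed, their span is $\GL(3)$-invariant and contains $x_{11}^2$, $x_{11}^2+2x_{12}^2+x_{22}^2$ and $x_{11}x_{22}+x_{12}^2$, hence also $x_{11}x_{22}-x_{12}^2$.

In case (i) it follows that $\xi$ annihilates $\Sym^2\Sym^2K$ for general, hence for all, $K$. These subspaces span $\Sym^2S_2$, and so $\xi=0$.

In case (ii) it follows that $\rho w$ annihilates $m^2$ for every linear combination $m$ of the $2\times2$ minors of $z|K$. In other words,
\begin{equation}\label{eq:minors}
\langle\rho,\,m\,\partial_wm\rangle=0\quad\text{for all }w\in W,
\end{equation}
and this again holds for all $K$.

We first take $m=\det_{K'}$ with $K'$ a general plane. Then $W\to\Sym^2K'^*$ is onto. For otherwise the rational map $\PP(V)\dashrightarrow\PP(W^*)$ would take general lines to lines, so that its image would be dense in a linear space, which forces $\dim W\le7$. Hence $\partial_wm$ runs over $\Sym^2K'$, and \eqref{eq:minors} shows that $\rho$ annihilates $S_{4,2}$.

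Now let $K$ be general of dimension $3$, choose $w\in W$ with $w|K\neq0$ and take $m(v)=\tr(av^\#)$. The product of $m$ with a linear form $\tr(bv)$ lies in $S_{4,2}(K)\oplus\CC\det_K$. Its coefficient of $\det_K$ is an invariant bilinear form, so equal to $c\tr(ab)$. Here $c\neq0$, since the determinant is a sum of such products. For the linear form $\partial_wm$ we have $\tr(ab)=(\partial_wm)(a)=2\tr(a^\#\,w|K)$, which is nonzero for general $a$. So by \eqref{eq:minors}, $\rho$ annihilates $\det_K$ and hence $S_{2,2,2}$. We conclude that $\rho\in S_6^*\cap\Sym^3T=R_6^*$.
\end{proof}

\subsection*{Recovering the Jacobian ideal}
The following is a case of Donagi's symmetrizer lemma \cite{donagi}. We give the proof because we need it for every smooth $F$.

\begin{lemma}\label{lemma:symm}
Let $(a,b)$ be $(2,3)$, $(1,2)$ or $(1,1)$. A linear map $\phi:R_a\to R_b$ with $x\phi(x')=x'\phi(x)$ for all $x,x'\in R_a$ is multiplication by a unique element of $R_{b-a}$.
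\end{lemma}
\begin{proof}
By duality this is the exactness of
\[
{\textstyle\bigwedge^2}R_a\otimes R_{7-a-b}\to R_a\otimes R_{7-b}\to R_{7+a-b}\to0.
\]
The same sequence for $S$ is exact, as one sees on monomials: in a set with $7+a-b>2a$ elements, any two $a$-element subsets are joined by a chain of such subsets in which consecutive members are disjoint. Exactness for $R$ follows, since $J_{7+a-b}=S_aJ_{7-b}$.
\end{proof}

\begin{corollary}\label{cor:symm}
The vector space $T$ and the subspace $R_6^*\subset\Sym^3T$ determine the embedding $T\subset S_2^*$ up to the action of $\GL(V)$. Locally this embedding can be chosen to depend continuously on that subspace.
\end{corollary}
\begin{proof}
The derivatives of the cubics in $R_6^*$ span $R_4^*$. Under the dualities $R_6^*\cong R_1$ and $R_4^*\cong R_3$, differentiation $R_6^*\times T^*\to R_4^*$ is up to a constant the product $R_1\times R_2\to R_3$. The case $(1,2)$ of the lemma recovers from it a second copy of $R_1$ with the product $R_1\times R_1\to R_2$. The case $(1,1)$ identifies the two copies up to a scalar. This yields the map $S_2\to R_2=T^*$ up to $\GL(V)$. Each step takes the image or the kernel of a linear map of constant rank, whence the continuity.
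\end{proof}

\section{The leading term of the theta function}

The intersection form on $H_5(Y;\FF_2)$ has a quadratic refinement $\kappa$ which is locally constant in $F$ and takes the value $1$ on every vanishing cycle; see Beauville \cite{beauville:mon}. Given a symplectic basis, we regard $\kappa(\alpha)$ and $\kappa(\beta)$ as vectors in $\{0,1\}^{21}$ and put
\[
\theta(u):=\sum_{n\in\ZZ^{21}+\kappa(\alpha)/2}\exp\Big(\pi\sqrt{-1}\,\big(n\cdot\tau n+n\cdot(2u+\kappa(\beta))\big)\Big).
\]
This is a function on $T$. The exact sequence $0\to T\to S_2^*\to V\to0$, in which $z$ is sent to $y\mapsto z(\partial_yF)$, gives $T$ a volume element. Let $\vol$ be its value on $(\alpha_1,\dots,\alpha_{21})$. By the theta transformation formula, a change of symplectic basis multiplies $\theta^8/\vol^4$ by the exponential of a quadratic form. In particular the divisor $\Theta$ of $\theta$ on the intermediate Jacobian involves no choices.

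\begin{theorem}\label{thm:cone}
For every smooth $F$, the Taylor expansion of $\theta$ at the origin begins with a nonzero multiple of $f$.
\end{theorem}

\subsection*{The Segre cubic}
Let $F_0$ be the form $\sum_{i=1}^8x_i^3$ on the hyperplane $\sum x_i=0$. Its singular points are $35$ nodes, given by the vectors $\eps\in\{\pm1\}^8$ with sum zero, taken up to sign. Evaluation at $\eps$ is an element $\eps^2\in T(F_0)$. The discriminant $\Delta$ is an irreducible polynomial on $S_3$ of degree $7\cdot2^6=448$. On a small ball $U$ around $F_0$ it is a unit times $\prod_\eps t_\eps$, where $t_\eps(F)$ is the critical value of $F$ near $\eps$ in an affine chart. For smooth $F\in U$ we have disjoint vanishing cycles $v_\eps$. Let $L\subset H_5(Y)$ be their span.

\begin{lemma}\label{lemma:segre}
The sublattice $L$ is isotropic, primitive and of rank $21$. Its elements extend to holomorphic sections of $T$ over $U$. The values at $F_0$ define an isomorphism $L\otimes\CC\cong T(F_0)$ which, for suitable orientations, takes $v_\eps$ to $c\,\eps^2$ with $c\ne0$ independent of $\eps$.
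\end{lemma}
\begin{proof}
Normalize $\eps_8=1$ and put $p_i:=(1+\eps_i)/2$, so that the nodes correspond to the $3$-element subsets of $\{1,\dots,7\}$. Over any field, the polynomials of degree $\le d$ in the indicator functions $p_i$ span a space of functions of dimension $\ge\binom nd$ on the $k$-element subsets of an $n$-element set, provided $d\le k\le n-d$. This well-known fact is clear if $d=0$, $k=d$ or $k=n-d$. The other cases follow by induction, by restricting to $p_n=0$ and looking at the multiples of $p_n$ in the kernel. So the functions $1,p_i,p_ip_j$ span at least $21$ dimensions over every field. They are restrictions of quadrics, and hence the $\eps^2$ span $T(F_0)$.

In Morse coordinates near a node, $Y$ has the equation $\sum_{i=1}^6\xi_i^2=t$. The integral over the vanishing sphere of $\Res\big(\phi\,d\xi/(\sum\xi_i^2-t)\big)$ is a holomorphic function of $t$ that begins with a nonzero constant times $\phi(0)t^2$. By differentiating twice we see that $\int_{v_\eps}\omega_Q$ is holomorphic on $U$, with value $c_\eps Q(\eps)$ at $F_0$, where $c_\eps\ne0$. The symmetry group $\Scal_8$ shows that the $c_\eps$ agree up to sign. As $L$ is isotropic, its rank is at most $21$. This proves all but the primitivity.

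For that we construct a dual cycle. In the chart $x_1+x_2+x_3=1$ put $x'=(x_1,x_2,x_3)$ and $x''=-(x_4,\dots,x_8)$. The Segre cubic is then given by $g_3(x')=g_5(x'')$, where $g_k$ is the sum of cubes on the hyperplane $\sum_{i=1}^kx_i=1$. The critical values of $g_3$ are $1,\frac19$ and those of $g_5$ are $1,\frac19,\frac1{25}$. The five nodes with $\eps_1=\eps_2=\eps_3$ lie at level $\frac19$ and the others at level $1$. Let $D'$ be the Lefschetz thimble of $g_3$ over $[\frac1{25},\frac19]$. For real $\xi$ with $\sum\xi_i=0$ and $\sum\xi_i^2=1$ we have
\[
g_5\big(\tfrac15+s\xi_1,\dots,\tfrac15+s\xi_5\big)=\tfrac1{25}+\tfrac35s^2+s^3\textstyle\sum\xi_i^3,\qquad \sum\xi_i^3\ge-3/\sqrt{20}.
\]
So on each ray $s>0$ this function has positive derivative until it reaches $\frac19$. The derivative vanishes at that moment only for the five rays on which the inequality is an equality, and these end in the five critical points. The segments thus obtained make up a $4$-disc $D''$.

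The locus $g_3=g_5$ in $D'\times D''$ is a join $S^1*S^3$, hence a $5$-sphere. It contains our five nodes and no others. In Morse coordinates at each of them it is the real half cone $\xi_1^2+\dots+\xi_5^2=\xi_6^2$, $\xi_6\ge0$. On a nearby smooth fibre we replace the half cone by one sheet of a two-sheeted hyperboloid, which meets the vanishing sphere transversally in one point. We obtain a class whose intersection number with $v_\eps$ is $\pm1$ if $\eps_1=\eps_2=\eps_3$, and zero otherwise.

This function of $\eps$ is a linear form on $L$, so it is the restriction of a quadric $Q$. The identity
\[
\sum_{s\in\{\pm1\}^4}s_1s_2s_3s_4\,Q(s_1,s_2,s_3,s_4,-s_4,-s_1,-s_2,-s_3)=0
\]
and its transforms under $\Scal_5$ show that the five signs agree. By symmetry, the image of the intersection map $H_5(Y)\to\ZZ^{35}$ contains the indicator function of $\eps_i=\eps_j=\eps_k$ for all distinct $i,j,k\le 8$. These functions are $p_ip_j$ and $1-p_i-p_j-p_k+p_ip_j+p_ip_k+p_jp_k$. Since $\sum_{j\ne i}p_ip_j=2p_i$ and $\sum_{i<j}p_ip_j=3$, the image contains successively $p_i-p_j$, $1-p_i$, $2$, $1$ and $p_i$. So the intersection map has rank $\ge21$ modulo every prime, and this means that $L$ is primitive.
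\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
We first work over $U$ and take for $(\alpha_i)$ a basis of $L$. By the Picard-Lefschetz formula and the nilpotent orbit theorem,
\[
\tau=\frac1{2\pi\sqrt{-1}}\sum_\eps(\log t_\eps)\,v_\eps\otimes v_\eps+\tau_0
\]
with $\tau_0$ holomorphic on $U$ (at first outside codimension two, and then everywhere). By the lemma there is a linear form $n_0$ on $L$ with $n_0(v_\eps)=\frac12$ for all $\eps$. As $\kappa(v_\eps)=1$, the theta series is a sum over $n\in n_0+L^*$. The term indexed by $n$ is a unit times $\prod t_\eps^{n(v_\eps)^2/2}$, and these exponents lie in $\frac18+\ZZ_{\ge0}$. Since $\sum n(v_\eps)^2$ is positive definite, the series for $\theta/\prod t_\eps^{1/8}$ converges to a holomorphic function over $U$ if $U$ is small. Its value at $F_0$ is
\[
\sum_n c_n\exp\big(2\pi\sqrt{-1}\,n(u)\big),\qquad c_n\ne0,
\]
where the sum is over the $n$ with $n(v_\eps)=\pm\frac12$ for all $\eps$.

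Let $h_1,\dots,h_7$ be the nonconstant rows of a normalized Hadamard matrix of order $8$. They are pairwise orthogonal nodes. Both $\sum_\eps\eps^2$ and $\sum_ih_i^2$ are multiples of the standard quadratic form, and a comparison of traces gives $\sum_\eps v_\eps=5\sum_iv_{h_i}$. So the $n$ in our sum take at most eight values on this vector, and the largest one, $35/2$, is taken by $n_0$ only. On the line spanned by this vector we therefore get a nontrivial combination of at most eight exponentials. It vanishes at the origin to order at most $7$. Hence the order of vanishing $m$ of $\theta$ at the origin for general $F$ is at most $7$.

Let $\theta_m$ be the term of degree $m$. Then
\[
s(F,z):=\theta_m(z)^8\big/\big(\vol^4\Delta(F)\big),\qquad z\in T(F),
\]
is independent of the symplectic basis, is $\SL(V)$-invariant and is not identically zero. It is a holomorphic function on the total space of $T$ over the smooth locus, and we just saw that it extends over $U$. A holomorphic function on the complement of an irreducible hypersurface which extends across one of its points extends across all of them (consider its Laurent coefficients). So $s$ is holomorphic over all $F$ that do not define a cone.

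If we replace $F$ by $tF$, then each $\alpha_i\in S_2^*$ is multiplied by $t^{-3}$. So $\theta_m$ is multiplied by $t^{3m}$ and $\vol$ by $t^{-63-7}$. It follows that $s$ is homogeneous in $F$ of degree
\[
24m+280-448=24(m-7)\le0.
\]
Now fix a nondegenerate $z$. The $F$ with $z\in T(F)$ form a vector space of dimension $\ge77$, whereas the cones depend on at most $62$ parameters. So $s(\cdot,z)$ is an entire function on that vector space. It is nonzero for some such $z$, because $f\ne0$ by Lemma \ref{lemma:det}(i). Hence $m=7$ and $s$ depends on $z$ only. Being invariant and of degree $56$, it is a nonzero constant times $\det(z)^8$. Since $\vol^4\Delta$ has no zeros on the smooth locus, the theorem follows.
\end{proof}

\begin{corollary}\label{cor:indep}
If $\xi\in\Sym^2T$ and $c\in\CC$ satisfy $(\xi+c)[\theta]=0$, then $\xi=0$ and $c=0$. The divisor $\Theta$ is irreducible and normal.
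\end{corollary}
\begin{proof}
The equation implies $\xi[f]=0$, so that Proposition \ref{prop:symbols}(i) applies. The theta function of a product of principally polarized abelian varieties does satisfy an equation of this form, with $\xi$ the product of tangent vectors to the two factors. So $\Theta$ is irreducible, and it is then normal by Ein-Lazarsfeld \cite{el}.
\end{proof}

\section{Differential equations for the theta function}

In this section we prove:

\begin{theorem}\label{thm:kdv}
Let $F$ be smooth, let $\ell\in V$ be such that $\dim W_\ell=14$ and let $w\in W_\ell$ have rank $\ge3$. Then there are unique $\xi\in\Sym^2T$ and $c\in\CC$ such that
\[
(\rho_\ell w+\xi+c)[\theta]=0.
\]
Moreover, in $\Sym^2(S_2^*)$ we have $\xi\equiv-6wz_\ell$ modulo $S_4^*+wT$.
\end{theorem}

By Lemma \ref{lemma:det}(i) a general $w\in W_\ell$ has rank $\ge3$. So by linearity an equation with leading part $\rho_\ell w$ exists for every $w\in W_\ell$.

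\subsection*{Fivefolds with a given hyperplane section}
Choose coordinates $\ell,x_1,\dots,x_6$ and a smooth cubic form $C(x_1,\dots,x_6)$. The substitutions $x_i\mapsto x_i+c_i\ell$, $\ell\mapsto c_0\ell$ act on the affine space of the forms $F=C+\ell Q$, $Q\in S_2$. The $c_i$ with $i\ge 1$ can be used to put the part of $Q$ without $\ell$ in a fixed complement of $J_2(C)$. So after removal of the orbit of $C$, the orbit space is the weighted projective space
\[
B=\PP(1^{15},2^6,3).
\]
Its coordinates of weight one are the linear forms on $S_2$ that vanish on $\ell V+J_2(C)$. Where these are not all zero the action is free. The tangent space of the orbit of $F$ is $\ell J_2(F)$, so that the tangent space of $B$ is $R_2$ and its cotangent space is $T$.

The main result from the literature that we use is the following compactification of the integrable system of \cite{im}.

\begin{theorem}[Liu-Liu-Xu \cite{llx}]
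For very general $C$ there exists a projective, $\QQ$-factorial, terminal, irreducible symplectic variety $M$ of dimension $42$ with a Lagrangian fibration $\pi:M\to B$ which over a dense open subset $B^\circ$ is the family of the intermediate Jacobians.
\end{theorem}

We fix such a $C$ and shrink $B^\circ$ whenever this is convenient. The singular locus of $M$ has codimension $\ge3$. The regular locus carries a symplectic form $\sigma$ which spans the holomorphic $2$-forms on a resolution and defines a class in $H^2(M;\CC)$. On divisor classes the Beauville-Bogomolov form is, up to a positive factor,
\[
q(D,D')=\int_M(\sigma\bar\sigma)^{20}DD',
\]
and it satisfies the Fujiki relation $D^{42}=c_M\,q(D,D)^{21}$ with $c_M>0$; see \cite{schwald}, \cite{bl}.

We next make $\sigma$ explicit, following the pattern of Donagi-Markman \cite{dm}. A locally constant class $\gamma\in H_5(Y)$ defines the $1$-form $Q\mapsto\int_\gamma\omega_Q$ on our affine space. It is closed, because its derivative $-3\int_\gamma\Res(\ell QQ'\Omega/F^4)$ is symmetric in $Q$ and $Q'$. It also vanishes on the orbits. So there are local coordinates $a_i$ on $B^\circ$ with $da_i=\alpha_i$, and $\sigma_0:=\sum da_i\wedge du_i$ is a well-defined symplectic form on $\pi^{-1}B^\circ$. By \eqref{eq:ivhs} the functions $\rho_{ijk}:=(4\pi\sqrt{-1})^{-1}\partial\tau_{ij}/\partial a_k$ are the symmetric coefficients of $\rho_\ell$. The heat equation thus reads
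\begin{equation}\label{eq:heat}
\frac{\partial\theta}{\partial a_k}=\sum_{i,j}\rho_{ijk}\theta_{ij},\qquad\text{where }\rho_\ell=\sum_{i,j,k}\rho_{ijk}\alpha_i\alpha_j\alpha_k.
\end{equation}
From here on, subscripts on $\theta$ denote derivatives along $T$.

\begin{lemma}
The form $\sigma$ is a constant multiple of $\sigma_0$.
\end{lemma}
\begin{proof}
Contraction with $\sigma$ is an isomorphism $\psi$ from the tangent space $R_2$ of $B^\circ$ onto the space $T^*=R_2$ of $1$-forms on the fibre. The integral of $\sigma$ over a cycle $\gamma$ of the fibre is the $1$-form $\gamma\circ\psi$, which is therefore closed. If we apply this to the $\alpha_i$ and the $\beta_j$, we get $\sum_id\tau_{ij}\wedge(\alpha_i\circ\psi)=0$. By \eqref{eq:ivhs} this says that $\ell Q\psi(Q')=\ell Q'\psi(Q)$ in $R_5$. So by Lemma \ref{lemma:symm} the map $\ell\psi^{-1}:R_2\to R_3$ is multiplication by some $\ell'\in V$.

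In particular $\ell'R_2\subset\ell R_2$, so that $R/(\ell,\ell')$ has dimension $\ge35-21=14$ in degree three. If $\ell$ and $\ell'$ were independent, this ring would be a quotient of a complete intersection of five quadrics in five variables, and that dimension would be at most $10$. So $\ell'\in\CC\ell$. Multiplication $\ell:R_2\to R_3$ is injective for general $(F,\ell)$, as it is for the Fermat form and the sum of the variables. Hence $\psi$ is a scalar function, and it is constant because the forms $\psi\,da_i$ are closed.

Now $\sigma$ is the sum of a nonzero multiple of $\sigma_0$ and a form pulled back from $B^\circ$. The birational involution $-1$ of $M$ has $\sigma$ as an eigenvector. It negates the first summand and fixes the second, so the second is zero.
\end{proof}

\subsection*{The square of the theta divisor}
We also write $\Theta$ for the closure in $M$ of the union of the theta divisors, and $H$ for the pull-back of the class of a weight one coordinate.

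\begin{proposition}\label{prop:square}
We have $q(\Theta,\Theta+2H)=0$.
\end{proposition}
\begin{proof}
Since $H^{42}=0$ we have $q(H,H)=0$. We apply the Fujiki relation to $x\Theta+H$ and compare the coefficients of $x^{21}$ and $x^{22}$. This shows that $q(\Theta,H)\neq 0$ and that
\begin{equation}\label{eq:fujiki}
\frac{q(\Theta,\Theta)}{2q(\Theta,H)}=\frac{\Theta^{22}H^{20}}{22\,\Theta^{21}H^{21}}.
\end{equation}
We compute the right hand side on the preimage $M_\Gamma$ of a curve $\Gamma\subset B$ cut out by $20$ general very ample divisors. Let $e$ be the degree of a weight one coordinate on $\Gamma$.

For general $F$, the pencil $F+t\ell^3$ has $64$ singular members with $t$ finite, each with one node. Their vanishing cycles generate $H_5(Y)$ and have a connected intersection graph. The discriminant has weight $448\cdot3/7=192=3\cdot64$ on $B$, so it is monic in $t$ up to a constant, and reduced. Hence $\Gamma$ meets it transversally in $\delta=192e$ points, all of which represent cubics with one node. By the Lefschetz theorem on fundamental groups, the monodromy over $\Gamma$ acts irreducibly on $H_5(Y;\CC)$.

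Let $N\to\Gamma$ be Mumford's compactification \cite{mumford} of the family of intermediate Jacobians by rank one degenerations, and let $\lambda$ be the determinant of its Hodge bundle. The total space $N$ is smooth, the fibres are irreducible with normal crossings, and $K_N$ is the pull-back of $K_\Gamma+\lambda$. Since $\kappa$ is $1$ on the vanishing cycles, the closure of our theta divisor is the usual relatively ample one.

We claim that $M_\Gamma\cong N$. By Bertini and adjunction, $M_\Gamma$ is terminal and its canonical class is the pull-back of $K_\Gamma-K_B$. So both varieties are minimal models over $\Gamma$, and the birational map between them is an isomorphism in codimension one \cite[Theorem 3.52]{km}. Let $A$ be the transform on $N$ of an ample divisor on $M_\Gamma$. On a smooth fibre its class is invariant under monodromy, hence is a positive multiple $k\Theta$. The same then holds on a singular fibre $N_0$. Indeed, as $N_0$ is irreducible, the Clemens-Schmid sequence shows that $H^2(N_0;\QQ)$ injects in the cohomology of a nearby fibre. So $A$ is relatively ample, which proves the claim. A comparison of the canonical classes now gives $\deg\lambda=-K_B\cdot\Gamma=30e$.

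On $N$ we have Mumford's formula \cite{mumford}
\[
\Theta^{22}=22!\,\big(\tfrac12\deg\lambda-\tfrac1{12}\delta\big).
\]
(We recall where it comes from. The direct image of $\mathcal O(k\Theta)$ is locally spanned by the $k^{21}$ standard theta functions of order $k$ divided by $\theta^k$. Up to a finite group these have weight $(1-k)/2$. Along a singular fibre their orders are $j^2/2k-k/8$, with $j$ equidistributed in $[-k/2,k/2]$. So the direct image has degree $k^{22}(\frac12\deg\lambda-\frac1{12}\delta)+O(k^{21})$, and Riemann-Roch gives the formula.)

Thus $\Theta^{22}=22!\,(15-16)e$ on $M_\Gamma$, whereas $\Theta^{21}H=21!\,e$. So \eqref{eq:fujiki} equals $-1$.
\end{proof}

\subsection*{The characteristic vector field}
The Hamiltonian vector field of a local equation of $\Theta$ is tangent to $\Theta$. At a smooth point of $\Theta$ it spans the kernel of $\sigma|\Theta$. Over $B^\circ$ it is, up to a unit,
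\[
\chi=\sum_k\Big(\theta_k\frac{\partial}{\partial a_k}-\frac{\partial\theta}{\partial a_k}\frac{\partial}{\partial u_k}\Big).
\]

\begin{corollary}\label{cor:divisible}
Let $h$ be the quotient of two independent coordinates of weight one. Over the part of $B^\circ$ where $h$ is regular, $\chi^2h/\chi h$ is holomorphic on $\Theta$.
\end{corollary}
\begin{proof}
Let $P$ be the polar divisor of $h$ on $M$. The Poisson brackets of $h$ with local equations of $\Theta$ define a section of $\mathcal O(\Theta+2P)$ on the part of $\Theta$ in the regular locus of $M$. This section is not zero, since a theta divisor is not tangent to a nonzero constant vector field. The class $H-P$ is represented by an effective $\QQ$-divisor which does not contain $\Theta$. So $\Theta\cdot(\Theta+2H)$ is represented by an effective cycle of dimension $40$ in which every component $D$ of the zero divisor of $\chi h$ on $\Theta$ occurs.

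The integral of $(\sigma\bar\sigma)^{20}$ over each component of this cycle is $\ge0$, and by Proposition \ref{prop:square} the total is zero. Hence $\sigma^{20}$ vanishes on $D$. Over $B^\circ$ the variety $\Theta$ is normal by Corollary \ref{cor:indep}, so it is smooth at a general point of $D$. There the vanishing of $\sigma^{20}|D$ means that $\chi$ is tangent to $D$. So the logarithmic derivative $\chi(\chi h)/\chi h$ has no pole along $D$, and by normality it is holomorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kdv}]
Uniqueness follows from Corollary \ref{cor:indep}.

Suppose first that $F=C+\ell Q_0$ with $C$ very general and $F$ representing a point of $B^\circ$. A coordinate $z$ of weight one satisfies $z(\partial_yF)=\ell(y)z(Q_0)$. So $W_\ell$ consists of those which vanish at $Q_0$, and we may take for $z_\ell$ one that has the value $1$ there. Put $h:=w/z_\ell$, so that
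\[
h(Q_0+Q)=w(Q)-w(Q)z_\ell(Q)+\cdots.
\]
Let $(h_{ij})$ be the Hessian of $h$ at $F$ in the coordinates $a_i$ and put $\eta:=\sum h_{ij}\alpha_i\alpha_j\in\Sym^2T$. The quadratic term of $a_i(Q_0+Q)$ is $-\frac32\int_{\alpha_i}\Res(\ell Q^2\Omega/F^4)$, which lies in $S_4^*$. So by the chain rule
\[
\eta\equiv-2wz_\ell\pmod{S_4^*}.
\]

On the fibre over $F$ we have $\chi h=\theta_w$, and \eqref{eq:heat} gives
\[
\chi^2h=\sum h_{ij}\theta_i\theta_j+\sum\rho_{ijk}(\theta_k\theta_{ijw}-\theta_{ij}\theta_{kw}).
\]
On the other hand, on the locus $\theta=0$ we have
\begin{align*}
(\rho_\ell w)[\theta]&=-2\theta_w\sum\rho_{ijk}\theta_{ijk}-6\sum\rho_{ijk}(\theta_k\theta_{ijw}-\theta_{ij}\theta_{kw}),\\
\eta[\theta]&=-2\sum h_{ij}\theta_i\theta_j.
\end{align*}
So $\Phi:=(\rho_\ell w+3\eta)[\theta]$ equals $-2\theta_w\sum\rho_{ijk}\theta_{ijk}-6\chi^2h$ there. By Corollary \ref{cor:divisible} this is divisible by $\theta_w$.

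Like every bilinear derivative of $\theta$, $\Phi$ is a section of $\mathcal O(2\Theta)$ on the intermediate Jacobian. Hence $\Phi/\theta_w$ is a section of $\mathcal O_\Theta(\Theta)$, and every such section has the form $\theta_v$ with $v\in T$. Then $\Phi+\frac12(vw)[\theta]$ vanishes on $\Theta$, so it is a constant multiple of $\theta^2$. This proves the theorem for our $F$, with $\xi=3\eta+\frac12vw$.

The triples $(F,\ell,w)$ just treated are dense among those in the statement. If a sequence of them converges to such a triple, then the corresponding $(\xi,c)$ converge by the linear independence in Corollary \ref{cor:indep}. The congruence passes to the limit as well, because by Lemma \ref{lemma:det}(iii) the dimension of $S_4^*+wT$ is constant.
\end{proof}

\section{The period map for cubic hypersurfaces of dimension $\le5$}

Denote by $\Mcal$ the moduli space of smooth cubic fivefolds and by $\Psi:\Mcal\to\Acal_{21}$ the period map, which assigns to $Y$ its principally polarized intermediate Jacobian. By a \emph{Hodge isometry} we mean an isomorphism of integral cohomology groups that preserves the cup product and the Hodge decomposition. We do not ask that it preserve $\kappa$.

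\begin{theorem}\label{thm:main}
Let $Y$ and $Y'$ be smooth cubic fivefolds. For every Hodge isometry $\phi:H^5(Y')\to H^5(Y)$ there are a unique projective isomorphism $g:Y\to Y'$ and a unique sign such that $\phi=\pm g^*$. The period map $\Psi$ is an isomorphism of $\Mcal$ onto a locally closed subvariety of $\Acal_{21}$.
\end{theorem}
\begin{proof}
Choose equations $F$, $F'$ and symplectic bases that correspond under $\phi$. This identifies both $T(F)$ and $T(F')$ with $\CC^{21}$, and the two period matrices are equal, say to $\tau$. The two theta functions may have different characteristics, but they agree up to a translation and the exponential of an affine-linear function. So they define the same space
\[
\Ecal(\tau):=\{P\in\Sym^4\CC^{21}\oplus\Sym^2\CC^{21}\oplus\CC\ :\ P[\theta]=0\}.
\]
We mark the objects attached to $F'$ with a prime.

\emph{The Jacobian ideals agree.} Let $\ell$ be general. By Theorem \ref{thm:kdv} for $F'$, every element of $\rho'_\ell W'_\ell$ is the quartic part of an element of $\Ecal(\tau)$. By Theorem \ref{thm:cone} for $F$, such a quartic part annihilates $f$. So Proposition \ref{prop:symbols}(ii) gives $\rho'_\ell\in R_6^*$. It follows that $R_6'^*=R_6^*$ as subspaces of $\Sym^3\CC^{21}$. By Corollary \ref{cor:symm} we may, after a linear change of the variables in $F'$, assume that $T(F)=T(F')=T$ in $S_2^*$ and that our identification $T(F)\to T(F')$ is multiplication by a scalar $\zeta$.

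\emph{The cubics agree.} We now have $J'=J$. Hence $W'_\ell=W_\ell$ and $r'=br$ for some $b\in\CC^\times$, so that $\rho'_\ell=b\rho_\ell$. Let $\ell$ and $w\in W_\ell$ be general. Written as operators on $T(F')$, the elements of $\Ecal(\tau)$ that Theorem \ref{thm:kdv} provides for $F$ and $F'$ are
\[
\zeta^4\rho_\ell w+\zeta^2\xi+c\qquad\text{and}\qquad b\rho_\ell w+\xi'+c'.
\]
By Corollary \ref{cor:indep} they are proportional, and so $\xi'=b\zeta^{-2}\xi$. The congruence in Theorem \ref{thm:kdv} and Lemma \ref{lemma:det}(iii) now give $z'_\ell\equiv b\zeta^{-2}z_\ell$ modulo $T$. In other words,
\[
z'_\ell(\partial_yF)=b\zeta^{-2}\ell(y)=z'_\ell(b\zeta^{-2}\partial_yF')\quad\text{for all }y\in V^*.
\]
Since the $z'_\ell$ span $J_2^*$, we find that
\begin{equation}\label{eq:final}
F=b\zeta^{-2}F'.
\end{equation}
In particular $Y=Y'$.

\emph{The isometry is $\pm1$.} We may now rescale $F'$ so that $F'=F$. This changes $\zeta$ and makes $b$ equal to $1$. Then \eqref{eq:final} says that $\zeta^2=1$. This proves the existence of $g$.

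\emph{Uniqueness.} Suppose that an element of $\GL(V)$ preserves $Y$ and acts as $\pm1$ on $H^5(Y)$. Then it acts as a scalar on $T\subset S_2^*$ and hence preserves the kernel of every element of $T$. By Lemma \ref{lemma:det}(ii) it preserves a general $3$-dimensional subspace of $V$, so it is a scalar.

\emph{The map $\Psi$ is an embedding.} We have shown that $\Psi$ is injective and that the stabilizer of $\tau$ in $\Sp(42,\ZZ)$ is $\{\pm1\}\times\operatorname{Aut}(Y)$. By \eqref{eq:ivhs} the universal deformation of $Y$ is immersed in the Siegel upper half space. On taking quotients we see that $\Psi$ is an embedding near each point of $\Mcal$. It remains to prove that $\Psi$ is a homeomorphism onto its image.

So let $F_n$ be smooth forms with period matrices $\tau_n$ that converge to the period matrix $\tau$ of $F$. Let $\iota_n:\CC^{21}\to T(F_n)$ and $\iota:\CC^{21}\to T(F)$ be the corresponding coordinates. By Corollary \ref{cor:indep}, a sequence of elements of $\Ecal(\tau_n)$ whose quartic parts converge has a limit in $\Ecal(\tau)$. For every $\rho\in R_6^*(F_n)$ there is a $14$-dimensional subspace $W$ such that $\rho W$ consists of quartic parts of $\Ecal(\tau_n)$: this holds for general $\rho$ and is a closed condition. So by Proposition \ref{prop:symbols}(ii), every limit of the subspaces $R_6^*(F_n)\subset\Sym^3\CC^{21}$ equals $R_6^*(F)$.

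By Corollary \ref{cor:symm} we can then change the variables in $F_n$ in such a manner that $\zeta_n^{-1}\iota_n\to\iota$ in $\Hom(\CC^{21},S_2^*)$ for suitable scalars $\zeta_n$. The Jacobian ideals converge, and so $b_n^{-1}r_{F_n}\to r_F$ for suitable scalars $b_n$. We apply Theorem \ref{thm:kdv} to a general $\ell$ and to elements of $W_\ell(F_n)$ that converge to a general $w\in W_\ell(F)$. The comparison made above now gives $b_n^{-1}\zeta_n^2\xi_n\to\xi$. Hence $b_n^{-1}\zeta_n^2z_\ell(F_n)\to z_\ell(F)$ for suitable representatives, and so $b_n\zeta_n^{-2}F_n\to F$. Thus the fivefolds converge to $Y$ in $\Mcal$.
\end{proof}

\subsection*{The image and automorphic forms}
The period map for fourfolds is open. To obtain a statement of that kind here, we must cut down the target. Let $\Zcal$ be the moduli space of principally polarized abelian varieties of dimension $21$ endowed with a symmetric theta divisor whose multiplicity at the origin is odd and at least seven. By Theorem \ref{thm:cone}, $\Psi$ lifts to $\Zcal$.

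\begin{corollary}
The lift $\Mcal\to\Zcal$ is an open embedding.
\end{corollary}
\begin{proof}
In the Siegel upper half space, $\Zcal$ is defined by the vanishing of the terms of degree $\le5$ of $\theta$. By the heat equation, its Zariski tangent space at a period matrix consists of the $\xi\in\Sym^2T$ with $\xi(\partial)f=0$. The map $\xi\mapsto\xi(\partial)\det$ takes $\Sym^2(S_2^*)$ to the span of the $5\times5$ minors. It is equivariant and nonzero, and it vanishes on $S_4^*$ because the determinant is affine-linear in a direction of rank one. So its kernel is $S_4^*$. By Lemma \ref{lemma:det}(i) the tangent space is therefore $R_4^*$, which is the image of the differential of the period map. So the lift is open, and it is an embedding by Theorem \ref{thm:main}.
\end{proof}

\begin{corollary}
The period map takes a Siegel modular form of weight $k$ for $\Sp(42,\ZZ)$ to an element of $\CC[S_3]^{\SL(V)}$ of degree $70k$. For $k$ sufficiently divisible these invariants embed $\Mcal$ in a projective space.
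\end{corollary}
\begin{proof}
If $\varphi$ is such a form, then $\varphi(\tau)/\vol^k$ is a well-defined invariant holomorphic function of the smooth form $F$, homogeneous of degree $70k$. Near the Segre cubic it is bounded, by Lemma \ref{lemma:segre} and the Koecher principle. As in the proof of Theorem \ref{thm:cone} it therefore extends to $S_3$, and so it is a polynomial. The second assertion follows from Theorem \ref{thm:main} and the Baily-Borel embedding of $\Acal_{21}$.
\end{proof}

\subsection*{Descent to lower dimensions}
As in \cite{fermat}, let $F_k$ be the sum of the cubes of the last $k$ variables and let $G_k=\Scal_k\ltimes\mu_3^k$ act on these variables. A smooth cubic $X$ of dimension $5-k$ with equation $F$ determines the fivefold $\hat X$ with equation $F+F_k$.

\begin{corollary}
Let $X$ and $X'$ be smooth cubics of dimension $5-k$, where $1\le k\le4$. Every $G_k$-equivariant Hodge isometry $H^5(\hat X')\to H^5(\hat X)$ is up to sign induced by a unique $G_k$-equivariant isomorphism. If the intermediate Jacobians of $\hat X$ and $\hat X'$ are isomorphic as principally polarized abelian varieties, equivariantly or not, then $X$ and $X'$ are projectively equivalent.
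\end{corollary}
\begin{proof}
The isomorphism given by Theorem \ref{thm:main} is equivariant because it is unique. For the second assertion, that theorem shows that $F+F_k$ and $F'+F_k$ are linearly equivalent. By Harrison \cite{harrison}, a nondegenerate form of degree $\ge3$ decomposes uniquely into indecomposable forms in separate variables. So we may cancel $F_k$.
\end{proof}

\begin{remark}
In two respects our results fall short of what one would like. First, for cubics of dimension $\le4$ the complement of the image is an explicit arrangement, and this identifies the whole algebra of invariants with an algebra of automorphic forms. We have shown that the image is dense and open in a component of $\Zcal$, but we have not determined its complement. Nor do we know whether the equations of Theorem \ref{thm:kdv} characterize the image; a characterization of this type is asked for in \cite[\S 9.3]{shibata}. Second, the method needs the Hodge structure to be that of an abelian variety, and so it says nothing about cubics of dimension $\ge6$.
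\end{remark}

\end{document}
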